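\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\bH}{\mathbb H}
\newcommand{\bK}{\mathbb K}
\newcommand{\bM}{\mathbb M}
\newcommand{\bX}{\mathbb X}
\newcommand{\CL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{result}[thm]{Result}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Local circular law for random block band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local circular law for non-Hermitian periodic block band matrices of size $n$ and bandwidth $b$ whose nonzero entries are iid with mean zero and finite moments of all orders. In the bulk, the circular law holds on every scale above $n^{\epsilon}\max\{n^{-1/2},b^{-1}\}$. For $b\ge\sqrt n$ this is the optimal scale. The entries may be real or complex and may be discrete. If they have stretched exponential tails, $n^\epsilon$ can be replaced by a power of $\log n$. The key technical tool is a weighted determinant, which we follow as the rows of the matrix are revealed.
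\end{abstract}

\maketitle

\section{Introduction}

In a random band matrix each coordinate interacts only with its neighbors, and the fine structure of the spectrum depends on the range of this interaction. For Hermitian matrices of size $n$, the eigenvectors pass from localized to delocalized when the bandwidth crosses $\sqrt n$ \cite{Dr,ER,YY}. Much less is known about the fine structure of non-Hermitian band matrices, particularly when the entries are not Gaussian.

Write $\lambda_1(A),\dots,\lambda_n(A)$ for the eigenvalues of an $n\times n$ matrix $A$, and $\mu_A=\frac1n\sum_i\delta_{\lambda_i(A)}$. If the entries of $A$ are iid with mean zero and variance one, then $\mu_{A/\sqrt n}$ tends to the uniform measure on the unit disk. This is the circular law \cite{Gi,Bai,TV}. The eigenvalues are typically at distance $n^{-1/2}$ from one another. The \emph{local} circular law \cite{BYY,TV2} says that, under tail assumptions, they remain uniformly distributed on disks of radius $n^{-1/2+\epsilon}$. It extends to matrices whose variances are all comparable \cite{AEK}, a condition which excludes band matrices.

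\subsection{The model and result}
We study the model of Jain, Jana, Luh and O'Rourke \cite{JJLO}.

\begin{dfn}[Periodic block band matrix]
Let $n=mb$ with $m\ge3$. Divide $[n]=\{1,\dots,n\}$ into $m$ consecutive \emph{blocks} of size $b$, numbered modulo $m$. The normalized periodic block band matrix $X$ with atom variable $\xi$ and bandwidth $b$ has independent entries. The entry $X_{ij}$ is a copy of $\xi/\sqrt{3b}$ if $i$ and $j$ lie in equal or adjacent blocks, and is zero otherwise.
\end{dfn}

The main theorem of \cite{JJLO} is the circular law for $X$ when $\xi$ has $4+\epsilon$ moments and $n^{32/33}\log n\le b\le c_0n$. Other profiles and narrower bands were treated by Tikhomirov \cite{Ti} and Han \cite{H1,H2,H3}. For the present model, Han proved the following.

\begin{thm}[Han \cite{H4}]
Let $\E\xi=0$, $\E|\xi|^2=1$ and $m\ge 4$. Suppose either that $\xi$ has a bounded density and a finite third moment and $b\to\infty$, or that $\xi$ is real and subgaussian and $b/\log n\to\infty$. Then $\mu_X$ converges in probability to the uniform measure on the unit disk.
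\end{thm}

Han and Song \cite{HS} obtained the circular law for all doubly stochastic profiles with vanishing variances, under a continuity condition on $\xi$. All of these statements concern regions of fixed size. On microscopic scales, Gaussian band matrices have been studied in \cite{SS} (characteristic polynomials) and \cite{H5} (eigenvalue statistics). Our main result is a local law for general entries.

\begin{thm}[Local circular law for random block band matrices]\label{thm:main}
Let $\xi$ be a complex random variable with mean zero, unit variance and finite moments of all orders. Fix $\tau,\epsilon,D>0$ and a $C^2$ function $f$ supported in the closed unit disk. For all large $n$, all bandwidths $b$, and all $z_0\in\C$ and $r\ge n^{-1/2}$ with $|z_0|+r\le1-\tau$,
\begin{equation}\label{eq:main}
\left|\sum_{i=1}^nf\Big(\frac{\lambda_i(X)-z_0}r\Big)-\frac{nr^2}\pi\int_\C f\right|\le n^\epsilon\Big(1+\frac{nr}b+\frac n{b^2}\Big)
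\end{equation}
with probability at least $1-n^{-D}$. If $\E\exp(|\xi|^\gamma)<\infty$ for some $\gamma>0$, then $n^\epsilon$ may be replaced by $(\log n)^{C_\gamma}$.
\end{thm}

In particular, a disk in the bulk of radius
\[
r\ge n^\epsilon\max\{n^{-1/2},b^{-1}\}
\]
contains $(1+o(1))nr^2$ eigenvalues. For $b\ge\sqrt n$, and so in the whole range of \cite{JJLO}, this reaches the eigenvalue spacing up to the factor $n^\epsilon$. For $b<\sqrt n$, the scale $b^{-1}$ is the spacing in a system of size $b^2$, which is the expected localization length. The proof uses the coupling between the blocks in an essential way, since the spacing in a single block is $b^{-1/2}$. For fixed $r$, the theorem gives the rate of convergence $n^\epsilon/b$, and the factor $1/b$ cannot be improved (Remark \ref{rem:sharp}).

The theorem has three limitations. It assumes more moments than the global results above. It does not treat the edge $|z|=1$. Finally, for $b\ll\sqrt n$ we do not decide whether the law persists between the scales $n^{-1/2}$ and $b^{-1}$.

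\subsection{Notation and overview}
We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, $P_A$ for the projection onto a set $A$ of coordinates, and $\mathbf 1$ for a vector of ones. Throughout,
\[
c=3b,\qquad |z|\le1-\tau/2,\qquad s=|z|^2,\qquad p=1-s,\qquad Y=X-zI .
\]
Constants $C,c_0,\dots$ may depend on $\tau$ and $f$.

Let $\CL$ be a small power of $n$ or, for the last assertion of the theorem, a large power of $\log n$. Consider the union of $\{|\xi|>\CL\}$ with an independent event of probability $n^{-D-3}$. The conditional second moment of $\xi$ on this union is at most $2$. Replace $\xi$ there by a symmetric two-point variable with the same conditional mean and variance. This leaves $X$ unchanged on an event $\Omega$ of probability $1-O(n^{-D-1})$, so we assume $|\xi|\le\CL$. An event holds \emph{with high probability} (w.h.p.) if the part of $\Omega$ on which it fails has probability $O(n^{-D'})$ for every $D'$.

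The notation $O_*(B)$ means a quantity bounded by $\CL^CB$, in operator norm for matrices. Exponents of $\CL$ are always absolute constants. We will prove \eqref{eq:main} with $O_*(1)$ in place of $n^\epsilon$. We may assume $b\ge\CL^{C_*}$ for a large absolute constant $C_*$, since otherwise the claim is trivial.

Section \ref{sec:det} attaches to each set $J$ of rows a potential $\Psi(J)$ and a matrix $R_J$. Section \ref{sec:block} computes their changes when one block of rows is added. Section \ref{sec:sweep} shows that the errors in $R_J$ do not accumulate along the band. Section \ref{sec:join} shows that $\Psi$ is almost additive. In Section \ref{sec:proof} we treat short pieces of the band, using the fact that the Laplacian of $\Psi$ controls the dependence of $R_J$ on $z$, and then add up the pieces. The appendix collects auxiliary tools.

Several ingredients have precedents. Row-by-row martingales for log-determinants go back to Girko; see \cite{NV}. Following a boundary subspace along the band, and comparing long systems with short ones, are central to \cite{H3,H4}. Our weights are suggested by the second moment of $\det Y$, which is the basis of \cite{HS}. Section \ref{sec:block} uses the cumulant method \cite{KKP,HK} along a characteristic of the Dyson equation, in the spirit of \cite{ER,YY}.

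\section{Weighted determinants}\label{sec:det}

Let $S_i$ be the union of the three blocks on which row $i$ is supported. For $J\subset[n]$, let $Y_J$ consist of the rows of $Y$ in $J$, and set
\[
H_J=\diag(h_j)=\sum_{i\notin J}\Big(\frac pcP_{S_i}+s\,e_ie_i^*\Big),\qquad
\bK_J=\begin{pmatrix}H_J&Y_J^*\\Y_J&0\end{pmatrix},
\]
\[
\Psi(J)=\log|\det\bK_J|+p|J| .
\]
Then $H_\emptyset=I$, $\Psi(\emptyset)=0$, and $\Psi([n])=\log|\det Y|^2+n(1-|z|^2)$. Expanding in the \emph{weights} $h_j$ gives
\begin{equation}\label{eq:CB}
|\det\bK_J|=\sum_{|B|=n-|J|}\Big(\prod_{j\in B}h_j\Big)|\det Y_{J,B^c}|^2 .
\end{equation}
If $i\notin J$, then $h_j\ge p/c$ on $S_i$. Expansion along row $i$ and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{eq:laplace}
\Psi(J\cup\{i\})\le\Psi(J)+C\log n .
\end{equation}

When $\bK_J$ is invertible, let $R=R_J$ be the upper left $n\times n$ corner of its inverse. Equivalently, $R=N(N^*HN)^{-1}N^*$, where the columns of $N$ form a basis of $\ker Y_J$. Hence
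\begin{equation}\label{eq:ward}
R\ge0,\qquad RHR=R,\qquad\tr H(R-I)=0 .
\end{equation}
If $B$ is chosen with probability proportional to its term in \eqref{eq:CB}, then $\Pb(j\in B)=h_jR_{jj}$.

Suppose $\bK'$ is obtained from $\bK$ by subtracting $W$ from $H$ and appending rows $Y'$, where $W$ and $Y'$ are supported on a set $S$ of columns. Taking Schur complements,
\begin{equation}\label{eq:update}
\Big|\frac{\det\bK'}{\det\bK}\Big|=\left|\det\begin{pmatrix}I-R_{SS}W&R_{SS}Y'^*\\Y'&0\end{pmatrix}\right|=:\mathcal D,\qquad R'=R+R\Theta R .
\end{equation}
The second identity holds when $\mathcal D\neq0$. In it, $\Theta$ is supported on $S\times S$ and defined by $d\log\mathcal D=-\tr(\Theta\,dR_{SS})$. It follows by differentiating the first identity in the Hermitian matrix $H$.

Now let $J$ be a union of blocks. The weights are constant on blocks and lie in $\{0\}\cup[p/3,1]$. By \eqref{eq:ward}, the restriction of $R$ to the columns of positive weight has norm at most $3/p$. A column is \emph{fresh} if it lies in no $S_i$ with $i\in J$. On fresh columns $H$ and $R$ act as the identity. The other columns of positive weight are \emph{active}. An \emph{interval} is a union of at most $m-2$ consecutive blocks. It has at most four active blocks.

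\begin{lem}\label{lem:curv}
Let $J$ be a nonempty interval with set $A$ of active columns. Then $R_{AA}$ extends to a smooth function of $z$, and there is a continuous function $\kappa\ge b$ such that
\[
\|\nabla R_{AA}\|_2^2+\|\Delta R_{AA}\|_1\le C\kappa,\qquad \Delta\Psi(J)\ge\kappa-C|J|,
\]
the latter in the sense of distributions.
\end{lem}

\begin{proof}
Only sets $B$ consisting of all fresh columns and $2b$ active columns contribute to \eqref{eq:CB}. The corresponding minors are polynomials in $z$, and the one with $B=J^c$ is nonzero. Up to signs, they are the Pl\"ucker coordinates of the projection of $\ker Y_J$ to $\C^A$. After division by their greatest common divisor $q$, they define a holomorphic curve in the Grassmannian. So locally there is a holomorphic $|A|\times2b$ matrix $N$ of full rank with
\[
|\det\bK_J|=|q|^2\det(N^*HN),\qquad R_{AA}=N(N^*HN)^{-1}N^* .
\]
Fix a point $w$. A holomorphic change of basis adds a harmonic function to $\log\det(N^*HN)$. We use one to arrange $N=N_0+(z-w)N_1+\cdots$ with $N_0^*HN_0=I$ and $N_0^*HN_1=0$ at $w$. Put $\kappa(w)=b+\tr N_1^*HN_1$. With $H$ frozen, we have at $w$
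\[
\partial R_{AA}=N_1N_0^*,\qquad\partial\bar\partial R_{AA}=N_1N_1^*-N_0N_1^*HN_1N_0^*,
\]
and $\partial\bar\partial\log\det(N^*HN)=\kappa-b$. On $A$, the matrix $H$ has bounded inverse and bounded derivatives. Its dependence on $z$ thus adds $O(\sqrt b)$ in Hilbert--Schmidt norm to the first derivatives, and $O(\sqrt{b\kappa})$ in trace norm to the second derivatives. Since $\log|q|$ is subharmonic and $\Delta p=-4$, the lemma follows.
\end{proof}

\section{Adding one block}\label{sec:block}

The \emph{test vectors} are the coordinate vectors and the normalized indicator vectors of the blocks. For a block $a$, put $\theta_a=\tr P_a(R-I)$.

\begin{dfn}
The matrix $R$ is \emph{$(\Lambda_0,\Lambda)$-regular} on a union of blocks if $|\theta_a|\le\Lambda$ for each of these blocks, and $|v^*(R-I)w|\le\Lambda_0b^{-1/2}$ for all test vectors $v,w$ supported there.
\end{dfn}

Let $J$ be a union of blocks. We add a block of rows which has a neighbor outside $J$. Its support $S$ consists of three blocks, which we number $1,2,3$ so that this neighbor is the third. In \eqref{eq:update} we have $Y'=Z-zE$ and $W=\frac p3I+sP_2$. Here $E=(0\ \ I\ \ 0)$, and $Z$ is $b\times c$ with iid entries $\xi/\sqrt c$. On $S$,
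\[
H_J\ge H^0:=\tfrac p3P_1+(s+\tfrac{2p}3)(P_2+P_3).
\]
In this section $R$ stands for $R_{SS}$ and is deterministic. We call it \emph{admissible} if $R\ge0$, $RH^0R\le R$, and $R$ is $(\Lambda_0,\Lambda)$-regular with $1\le\Lambda_0\le\Lambda\le b^{1/10}$. The exponents implicit in $O_*$ in this section do not depend on $\Lambda_0$ or $\Lambda$.

For $0\le t\le1$, put $Y_t=\sqrt tZ-zE$, $W_t=\frac{tp}3I+sP_2$ and
\[
\bH_t=\begin{pmatrix}-R&I&0\\I&-W_t&Y_t^*\\0&Y_t&-(1-t)I\end{pmatrix}=\bH_0+\sqrt t\,\bX+t\diag(0,-\tfrac p3,1).
\]
We denote the nine parts of such a matrix by superscripts. In \eqref{eq:update} we have $\mathcal D=|\det\bH_1|$ and $\Theta=(\bH_1^{-1})^{11}$. A direct computation gives $|\det\bH_0|=1$ and
\begin{equation}\label{eq:M}
\bM:=\bH_0^{-1}=\begin{pmatrix}0&I&-\bar zE^*\\I&R&-\bar zRE^*\\-zE&-zER&sERE^*-I\end{pmatrix}.
\end{equation}

\subsection{Invertibility}
\begin{lem}\label{lem:inv}
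There is an absolute constant $C_0$ such that, for admissible $R$ and each $t$, we have $\|\bH_t\|+\|\bH_t^{-1}\|\le\CL^{C_0}$ with probability $1-O(e^{-\sqrt b})$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:rect} we may assume $\|Z\|\le C\CL$. Put $B=I-R^{1/2}W_tR^{1/2}\ge0$ and $\Gamma=Y_tR^{1/2}$. We claim that
\begin{equation}\label{eq:two}
B+\Gamma^*\Gamma\ge\CL^{-C},\qquad(1-t)I+\Gamma\Gamma^*\ge\CL^{-C}.
\end{equation}
For $t\le1/2$ this holds because $W_t\le(1-p/6)H^0$. Let $t\ge1/2$.

The matrix $R^{1/2}H^0R^{1/2}$ is at most $I$ and has trace at least $1.6b$. Hence $R$ has at least $1.3b$ eigenvalues that are at least $1/10$. Lemma \ref{lem:rect}, applied to the span of their eigenvectors, gives the second bound.

For the first, let $V$ be the spectral subspace of $B$ for $[0,p/8]$. If $w\in V$ is a unit vector and $u=R^{1/2}w$, then $u^*Wu\ge1-p/8$ and $u^*(H^0-W)u\le p/8$. Thus $\|(P_2+P_3)u\|^2\le3/8$ and $\frac p3\|P_1u\|^2\ge1/2$. Summing over an orthonormal basis gives $\dim V\le\frac23\tr P_1R\le0.7b$. Lemma \ref{lem:rect}, applied to $R^{1/2}V$, shows that $\|\Gamma w\|\ge\CL^{-C}$ for unit $w\in V$. Since $B\ge p/8$ on $V^\perp$ and $\|\Gamma\|=O_*(1)$, this proves \eqref{eq:two}.

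Now suppose $\bH_t(g,u,\lambda)=(f_1,f_2,f_3)$ has norm at most one, and put $w=R^{1/2}g$. Then $u=f_1+R^{1/2}w$ and $g=f_2+W_tu-Y_t^*\lambda$. Moreover, $r_1=Bw+\Gamma^*\lambda$ and $r_2=\Gamma w-(1-t)\lambda$ are $O_*(1)$. With $\rho=1+\|w\|+\|\lambda\|$,
\[
w^*Bw+(1-t)\|\lambda\|^2=\Re(w^*r_1-\lambda^*r_2)=O_*(\rho).
\]
It follows that $\|\Gamma w\|^2+\|\Gamma^*\lambda\|^2=O_*(\rho)$ as well. By \eqref{eq:two}, $\rho=O_*(1)$.
\end{proof}

Choose a smooth real function $\psi$ which equals $\log|x|$ for $\frac12\CL^{-C_0}\le|x|\le2\CL^{C_0}$ and satisfies $\int|\hat\psi(u)|(1+|u|)^{10}du=O_*(1)$. From now on, for \emph{every} Hermitian $R$ and every $Z$, we set
\[
\bG=\bG_t=\psi'(\bH_t),\qquad\Theta=\bG_1^{11},\qquad F=\tr\psi(\bH_1)+pb,
\]
\[
Q(R,z)=-\frac1c\Re\Big(\E\xi^2\int_0^1\E\tr\big[\bG_t^{23}(\bG_t^{23})^T\big]dt\Big).
\]
On the event of Lemma \ref{lem:inv}, $\bG_t=\bH_t^{-1}$, and this remains true if one entry of $Z$ is changed within its range. On that event for $t=1$, the matrix $\Theta$ is the one in \eqref{eq:update} and $F$ is the increment of $\Psi$. By Lemma \ref{lem:conc}, for every deterministic $A$,
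\begin{equation}\label{eq:conc}
\tr A(\bG-\E\bG)\text{ is subgaussian with parameter }O_*(\|A\|_2/\sqrt b).
\end{equation}
Likewise $F-\E F$ is subgaussian with parameter $O_*(1)$.

\subsection{The expected increments}
For $\theta\in\mathbb R^3$, consider the following linear system for real $x$ and $\alpha$, in which $T=\alpha I+sxP_2$:
\begin{equation}\label{eq:sys}
\begin{aligned}
cx&=\theta_1+\theta_2+\theta_3+t\tr RTR,\\
c\alpha&=s\theta_2+ts\tr P_2RTR+t(1-2s)bx .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:sys}
Let $R$ be admissible. After division by $c$, the matrix of the system \eqref{eq:sys} has a bounded inverse. Let $T[\theta]$ be the solution for $t=1$. If $\theta\ge0$, then
\[
c_0b^{-1}(\theta_1+\theta_2+\theta_3)I\le T[\theta]\le Cb^{-1}(\theta_1+\theta_2+\theta_3)I .
\]
Moreover,
\begin{equation}\label{eq:cons}
\tr T[\theta]=\tfrac p3(\theta_1+\theta_2+\theta_3)+s\theta_2+\tr WRT[\theta]R .
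\end{equation}
\end{lem}

\begin{proof}
Write the system as $(x,\alpha)=\text{source}+t\,\mathsf M(x,\alpha)$. We omit terms $o(1)$. Regularity gives $\|P_\nu RP_\nu\|_2^2\ge b$ for each $\nu$. So the coefficient of $tbx$ in the second equation is at least $s^2+1-2s=p^2$, and $\mathsf M$ has nonnegative entries. The same lower bounds and $RH^0R\le R$ give
\[
\tr WR^2\le\tfrac73b,\qquad\tr WRP_2R\le(1-\tfrac p3)b,\qquad\tr RP_2R\le2b .
\]
Use the norm $\frac87p|x|+3|\alpha|$. The vector $\mathsf M(0,1)$ has norm at most $\frac87\cdot\frac73=\frac83$. The vector $\mathsf M(1,0)$ has norm at most $s(1-\frac p3)+\frac{2ps}{21}+1-2s\le p$. Thus $\mathsf M$ has norm at most $9/10$, and the inverse is bounded and nonnegative. For $\theta\ge0$ and $t=1$ we get $cx\ge\theta_1+\theta_2+\theta_3$ and $\alpha\ge p^2x/4$. Adding $p$ times the first equation to the second gives \eqref{eq:cons}.
\end{proof}

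Let $\Pi$ be the projection onto the span of the indicator vectors of the three blocks.

\begin{prop}\label{prop:block}
Let $R$ be admissible, with $\theta_\nu=\tr P_\nu(R-I)$.
\begin{enumerate}[(a)]
\item $\E\Theta=O_*(b^{-1/2})$.
\item $\E\Theta=T[\theta]+\Pi\Theta'\Pi+O_*(\Lambda_0/b)$, where $\Theta'=O_*(b^{-1/2})$.
\item $\E F=g(z)+Q(R,z)+O_*(\Lambda^2/b)$. Here $g$ is a polynomial in $z,\bar z$ of degree at most four, with coefficients $O_*(1)$ that do not depend on $R$.
\end{enumerate}
\end{prop}

\begin{proof}
Below, $j$ ranges over the second and $i$ over the third group of indices of $\bH_t$, so that $\bX_{ij}=Z_{ij}$ and $\bX_{ji}=\bar Z_{ij}$. We use Result \ref{res:cum}. The derivatives of $\bG$ that occur are always $O_*(1)$, and on the event of Lemma \ref{lem:inv} they are derivatives of an inverse. The complementary event is negligible.

\emph{Parts (a) and (b).} Put $x=c^{-1}\E\tr\bG^{22}-1$, $\alpha=c^{-1}\E\tr\bG^{33}+p/3$ and $\mathbb D=\diag(0,\alpha,x)$. For unit vectors $v,w$, expand $\E\,v^*\bX\bG w$. A term with $k$ derivatives has the form
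\[
O_*(c^{-(k+1)/2})\,\E\sum_{i,j}\bar v_l\,(\bG w)_{l'}\cdot(\text{$k$ factors among }\bG_{ii},\bG_{jj},\bG_{ij},\bG_{ji}),
\]
where $l,l'\in\{i,j\}$. The sum is $O_*(b)$. By the Cauchy--Schwarz inequality it is $O_*(\sqrt b)$ if one factor is off-diagonal. So the terms with $k=3$, the remainder with four derivatives, and the terms with $k=2$ that have an off-diagonal factor are all $O_*(1/b)$.

For $k=1$, the terms containing $\E\xi^2$ are $1/c$ times a product of $\bG$ and a part of its transpose, hence $O_*(1/b)$. The other terms with $k=1$ contain normalized traces of $\bG$, which fluctuate by $O_*(1/b)$ according to \eqref{eq:conc}. The identity $\bH_t\bG=I$ therefore yields
\[
I=(\bH_0-t\mathbb D)\E\bG+\E[\mathbb N\bG]+O_*(1/b),\qquad
\mathbb N=c^{-3/2}(\beta d_3d_2^T+\bar\beta d_2d_3^T).
\]
Here $d_\nu$ is the diagonal of $\bG^{\nu\nu}$, and $\beta=O_*(1)$ is deterministic. The matrix $\mathbb N$ has rank at most two and norm $O_*(b^{-1/2})$. Multiplying by $\bM$ and iterating once gives
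\begin{equation}\label{eq:EG}
\E\bG=\bM+t\bM\mathbb D\bM-\bM\,\E[\mathbb N\bG]+O_*(b^{-1}+\|\mathbb D\|^2).
\end{equation}
By \eqref{eq:M}, the diagonal parts of $\bM\mathbb D\bM$ are
\[
T=\alpha I+sxP_2,\qquad RTR,\qquad sERTRE^*+x(I-2sERE^*).
\]
Take the traces of the second and third parts of \eqref{eq:EG}. This shows that $(x,\alpha)$ solves \eqref{eq:sys} up to errors $O_*(1+b\|\mathbb D\|^2)$. At $t=0$ we have $\|\mathbb D\|=O(\Lambda/b)$. By Lemma \ref{lem:sys} and continuity in $t$, we get $\|\mathbb D\|=O_*(\Lambda/b)$ for all $t$, and $T=T[\theta]+O_*(1/b)$ at $t=1$. In particular $\E\bG=\bM+O_*(b^{-1/2})$, which contains (a).

Let $\bM_0$ be \eqref{eq:M} with $R=I$. By regularity and \eqref{eq:conc}, w.h.p.
\begin{equation}\label{eq:iso}
v^*(\bG-\bM_0)w=O_*(\Lambda_0b^{-1/2})\quad\text{for all test vectors }v,w .
\end{equation}
Thus $\|d_2-\mathbf1\|+\|d_3+p\mathbf1\|=O_*(\Lambda_0)$. Let $\mathbb N_0$ be $\mathbb N$ with $d_2,d_3$ replaced by $\mathbf1,-p\mathbf1$. Then $\E[\mathbb N\bG]=\mathbb N_0\bM+O_*(\Lambda_0/b)$. By \eqref{eq:M}, the matrix $(\bM\mathbb N_0\bM)^{11}$ is unchanged by multiplication with $\Pi$ on either side. This proves (b).

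\emph{Part (c).} We integrate
\[
\frac d{dt}\E\tr\psi(\bH_t)=\E\big[-\tfrac p3\tr\bG^{22}+\tr\bG^{33}\big]+t^{-1/2}\,\Re\sum_{i,j}\E Z_{ij}\bG_{ji}
\]
and expand the last sum. The first expectation and the terms with one derivative add up to
\[
-pb-\frac1c\E\big[(\tr\bG^{22}-c)(\tr\bG^{33}+pb)\big]-\frac1c\Re\Big(\E\xi^2\sum_{i,j}\E\bG_{ji}^2\Big).
\]
The middle term is $O_*(\Lambda^2/b)$, and the last integrates to $Q$.

A term with $k\ge2$ derivatives is $O_*(c^{-(k+1)/2})$ times a sum of products of $k+1$ entries. In each product, both $i$ and $j$ occur $k+1$ times. For $k=2$, \eqref{eq:iso} gives
\[
\sum\bG_{ji}^3=-b\bar z^3+O_*(\Lambda_0\sqrt b),\qquad
\sum\bG_{jj}\bG_{ji}\bG_{ii}=pb\bar z+O_*(\Lambda_0\sqrt b),
\]
and the other sums are conjugates of these. For $k=3$, the only product without off-diagonal factors has the sum
\[
\sum_j\bG_{jj}^2\sum_i\bG_{ii}^2=(c+O_*(\Lambda^2))(p^2b+O_*(\Lambda^2)).
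\]
The other products have at least two off-diagonal factors, and their sums are $O_*(b)$. For $k=4$ there is an off-diagonal factor, so the sums are $O_*(b^{3/2})$. The remainder with five derivatives is $O_*(b^2c^{-3})$. This proves (c), with
\begin{equation}\label{eq:g}
g(z)=-\tfrac16(\E|\xi|^4-2-|\E\xi^2|^2)p^2+O_*(b^{-1/2}).\qedhere
\end{equation}
\end{proof}

\section{Regularity along an interval}\label{sec:sweep}

A \emph{sweep} is a sequence of intervals $\emptyset=J_0\subset J_1\subset\cdots$ in which $J_1$ is one block, and blocks are then added alternately on the right and on the left. Every interval is reached by a sweep from a central block. We write $R_k=R_{J_k}$, and we write $\Theta_k$, $F_k$ and $T_k=T[\theta]$ for the quantities in the step from $J_k$ to $J_{k+1}$. The third block of $S$ is always fresh.

\begin{prop}\label{prop:sweep}
There are $\Lambda_0,\Lambda=O_*(1)$ such that, for each $z$ and each sweep, w.h.p.\ the following holds. Every step satisfies the bound of Lemma \ref{lem:inv} at $t=1$, and every $R_k$ with $k\le m-2$ is $(\Lambda_0,\Lambda)$-regular on the columns of positive weight.
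\end{prop}

\begin{proof}
We stop the sweep when one of the assertions first fails. Until then Section \ref{sec:block} applies conditionally on the past. No $O_*$ in this proof depends on $\Lambda$, which we choose last.

\emph{Step 1: entries.} Let $v,w$ be test vectors on columns of positive weight. By Proposition \ref{prop:block}(a) and \eqref{eq:conc}, one step changes $v^*Rw$ by $O_*(b^{-1/2})$, with an exponent independent of $\Lambda_0$. As long as $v$ is fresh we have $v^*Rw=v^*w$, and a block stays active for at most four steps. This gives the first regularity parameter $\Lambda_0=O_*(1)$, which we now fix.

\emph{Step 2: traces.} For $k\ge2$, the active blocks form a left pair $\mathsf L$ and a right pair $\mathsf R$, which we call the \emph{fronts}. Let $\mu_k=(h_a\theta_a)_a$, viewed as a signed measure on these four blocks. By \eqref{eq:ward} its total mass is zero. By Proposition \ref{prop:block}(b) and \eqref{eq:conc}, one step acts on the traces, up to errors $O_*(1)$, through the linear map
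\[
\theta_a\mapsto\theta_a'=\theta_a+\tr P_aRT[\theta]R .
\]
This map is nonnegative by Lemma \ref{lem:sys}. Let $h'$ be the new weights. For any input $\theta$, \eqref{eq:ward} and \eqref{eq:cons} give
\[
\sum h'_a\theta'_a-\sum h_a\theta_a=\tr(R-I)T[\theta]=O\Big(\frac\Lambda b\sum|\theta_a|\Big).
\]
After a negligible normalization we therefore have
\[
\mu_{k+1}=\mathsf P_k\mu_k+O_*(1),
\]
where $\mathsf P_k$ is a Markov kernel. It leaves the mass of the resting front in place. By the lower bound in Lemma \ref{lem:sys}, each block of the moving front sends a fraction at least $c_1>0$ of its mass to each block of the new front on that side.

Put $N_k=\frac12\|\mu_k\|_{\ell^1}$ and $M_k=\mu_k(\mathsf R)=-\mu_k(\mathsf L)$, so that $|M_k|\le N_k$. The kernel $\mathsf P_{k+1}\mathsf P_k$ dominates $c_1$ times a kernel which collapses each front to a single block. Hence
\begin{equation}\label{eq:N}
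\begin{gathered}
N_{k+1}\le N_k+O_*(1),\qquad|M_{k+1}-M_k|\le N_k+O_*(1),\\
N_{k+2}\le(1-c_1)N_k+c_1|M_k|+O_*(1).
\end{gathered}
\end{equation}
Also $N_2=O_*(1)$. It remains to control $M_k$.

\emph{Step 3: exchange between the fronts.} Let $\omega_k=\|(R_k)_{\mathsf{RL}}\|_2^2=O(b)$. Let $A_k=(R_kH^{\rm rest}R_k)_{SS}\ge0$, where $H^{\rm rest}$ is the restriction of $H$ to the resting front. Then $\|A_k\|\le C$, and $\tr A_k$ is comparable to $\omega_k$. By \eqref{eq:update},
\[
M_{k+1}-M_k=\mp\tr A_k\Theta_k,
\]
with the upper sign for a step on the right.

We claim that $\tr\Pi A_k=O_*(b^{-1}\sum_{j=k-4}^{k-1}\omega_j)$ for $k\ge6$. Suppose the step is on the right, and let $v$ be the normalized indicator of a block of $\mathsf R$. Consider the restriction of $v^*R_j$ to the left front. It vanishes at $j=k-4$, when $v$ is fresh. A step on the left multiplies it by a part of $I+\Theta_jR_j$, which has norm $O_*(1)$. A step on the right adds $v^*R_j\Theta_j(R_j)_{S\mathsf L}$. This has norm $O_*(\sqrt{\omega_j/b})$, by Proposition \ref{prop:block}(a) and \eqref{eq:conc} applied to each column. The claim follows.

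By \eqref{eq:conc}, the centered part of $\tr A_k\Theta_k$ is subgaussian with parameter $O_*(\sqrt{\omega_k/b})$. Combining the claim, Proposition \ref{prop:block}(b) and \eqref{eq:mart}, we find that w.h.p., for all $6\le k'\le k''$,
\begin{equation}\label{eq:current}
M_{k''}-M_{k'}=\sum_{k'\le k<k''}\big(\mp\tr A_kT_k+O_*(\omega_k/b)\big)+O_*(1).
\end{equation}

\emph{Step 4: conclusion.} Let $\Lambda_1$ be a large power of $\CL$, and let $\Lambda=6\Lambda_1/p$. Suppose $k_1$ is the first time with $N_{k_1}>\Lambda_1$. For a small constant $\eta>0$, call a time $k<k_1$ \emph{aligned} if $|M_k|\ge(1-\eta)\Lambda_1$. By \eqref{eq:N}, we have $k_1>10$, no time $k\le8$ is aligned, and $M_k$ has the same sign at consecutive aligned times.

Suppose $k$ is aligned and $M_k>0$. The negative part of $\mu_k$ on $\mathsf R$ and its positive part on $\mathsf L$ have total mass $N_k-M_k\le\eta\Lambda_1$. If $\eta$ is small, Lemma \ref{lem:sys} gives $\pm T_k\ge c_2\Lambda_1/b$, with the same sign convention as above. So the $k$th summand of \eqref{eq:current} is nonpositive when $\Lambda_1$ is large. The case $M_k<0$ is symmetric. Thus $|M_k|$ increases by at most $O_*(1)$ along any run of aligned times.

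Let $k$ be the last non-aligned time with $k\le k_1-2$. By \eqref{eq:N}, $N_{k+2}$ and $N_{k+3}$ are at most $(1-c_1\eta)\Lambda_1+O_*(1)$. By the previous paragraph, the same bound holds for $|M_j|$ with $k+2\le j\le k_1-2$. The last inequality of \eqref{eq:N} now gives $N_{k_1}\le(1-c_1\eta)\Lambda_1+O_*(1)<\Lambda_1$, a contradiction.
\end{proof}

\section{Joining intervals}\label{sec:join}

\subsection{Filling a gap}
Section \ref{sec:block} does not apply to a block whose two neighbors have both been revealed. We reveal such a block one row at a time, and stop shortly before the end.

\begin{lem}\label{lem:gap}
Let $a$ be a block of rows disjoint from $J$, with support $S$. Condition on $Y_J$, and suppose that $R_J$ exists and is regular on $S$ with parameters $O_*(1)$. There is an integer $K=O_*(1)$ such that, w.h.p., there is a set $U\subset a$ of size $K$ for which $J'=J\cup(a\setminus U)$ satisfies
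\[
\Psi(J')=\Psi(J)+O_*(1),\qquad\tr\big(\tfrac{pK}cP_S+sP_U\big)R_{J'}\le2K .
\]
\end{lem}

\begin{proof}
Reveal the rows of $a$ in a uniformly random order. Let $U$ be the set of remaining rows, let $t=|U|$, and let $R$ be the current matrix restricted to $S$. Put
\[
B_1=\tfrac{pt}cI,\qquad B_2=sP_U,\qquad\mu_\nu=\tr B_\nu(R-I).
\]
By \eqref{eq:ward}, $R(B_1+B_2)R\le R$. In particular $\|R\|\le c/(pt)$, and $sR_{kk}\le1$ for $k\in U$. We stop when $t=K$, or when one of the conditions
\begin{equation}\label{eq:stop}
\max_jR_{jj}\le2,\qquad|\mu_1|+|\mu_2|\le\sqrt t
\end{equation}
fails. We write $\delta$ for any quantity that is $O_*(t^{-1/2})$. No exponent depends on $K$, which is a large power of $\CL$.

\emph{One row.} Let the next row be $\mathbf x-ze_k^*$. Put $\sigma=\mathbf xR\mathbf x^*$, $\gamma=\mathbf xRe_k$ and $\rho=R_{kk}$. For every fixed $A$ with $0\le A\le R$, the Hanson--Wright and Hoeffding inequalities give, w.h.p.,
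\begin{equation}\label{eq:HW}
\mathbf xA\mathbf x^*=c^{-1}\tr A+O(\delta),\qquad\mathbf xAe_j=O(\delta).
\end{equation}
In particular $\sigma-1$ and $\gamma$ are $O(\delta)$. We also stop if one of these bounds fails, and discard that increment. This changes the conditional means below by negligible amounts.

We apply \eqref{eq:update} in two stages. First we append the row and remove the weight $se_ke_k^*$. This gives
\[
\mathcal D=|1-\bar z\gamma|^2+(\sigma-1)(1-s\rho)=1+O(\delta)
\]
and $R^+=R+R\Theta R$, where for Hermitian $A$
\begin{equation}\label{eq:row}
\mathcal D\tr A\Theta=-(1-s\rho)\mathbf xA\mathbf x^*+s(\sigma-1)A_{kk}+2\Re\big[(\bar z-s\bar\gamma)\mathbf xAe_k\big].
\end{equation}
Then we remove the weight $\frac pcI$. This multiplies the determinant by $\det(I-\frac pcR^+)$ and gives $R'=R^+(I-\frac pcR^+)^{-1}$, where $\|\frac pcR^+\|\le1/t$. The matrix $R^{1/2}\Theta R^{1/2}$ is a bounded combination of outer products of the bounded vectors $R^{1/2}\mathbf x^*$ and $zR^{1/2}e_k$. Consequently
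\begin{equation}\label{eq:inc}
\tr B(R'-R)=\tr A\Theta+\tfrac pc\tr A+\text{error},\qquad A=RBR .
\end{equation}
The error is $O(1/t)$ for $B=B_1,B_2$. It is $O((\delta+|zR_{jk}|)/t)$ for $B=e_je_j^*$.

\emph{Diagonal entries.} For $B=e_je_j^*$ we have $c^{-1}\tr A\le C/t$ and $\sum_{k\in U}|zR_{jk}|^2\le2$. The average of $s(\rho-1)$ over $k$ is $\mu_2/t=O(\delta)$. By \eqref{eq:row} and \eqref{eq:inc}, the increment of $R_{jj}$ is $O(\delta)$, its conditional mean is $O_*(t^{-3/2})$, and its conditional variance is $O_*(t^{-2})$. Freedman's inequality shows that, w.h.p., $R_{jj}=1+O(\delta)$ for all $j$, up to and including the stopping time.

\emph{Traces.} Put $u_1=\mu_1/(pt)$ and $u_2=\mu_2/t$. These are the conditional means of $\sigma-1$ and $s(\rho-1)$. Let $A_\nu=RB_\nu R$, $\alpha_\nu=c^{-1}\tr A_\nu$ and $\beta_\nu=\frac st\tr P_UA_\nu$. Now that $\rho=1+O(\delta)$, we have
\begin{equation}\label{eq:Dexp}
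\mathcal D=1+p(\sigma-1)-2\Re(\bar z\gamma)+O(\delta^2).
\end{equation}
Expanding \eqref{eq:row} and \eqref{eq:inc} to first order gives the conditional means
\begin{align*}
\E\tr B_\nu(R'-R)&=\alpha_\nu(u_2+p^2u_1)+\beta_\nu u_1+O(\delta^2),\\
\E\,s(R'_{kk}-1)&=u_2+s^2u_1+O(\delta^2).
\end{align*}
The change of $B_1$ subtracts $pu_1+O(1/t)$ from $\mu_1$. The change of $B_2$ subtracts $s(R'_{kk}-1)$ from $\mu_2$. Hence the increment of $\mu=(\mu_1,\mu_2)^T$ is $O(\delta)$, and its conditional mean is
\[
\frac1t\begin{pmatrix}-1+p\alpha_1+\beta_1/p&\alpha_1\\p\alpha_2+(\beta_2-s^2)/p&-1+\alpha_2\end{pmatrix}\mu+O(\delta^2).
\]
Up to errors $O(\delta)$, we have $\alpha_1+\alpha_2\le1$ and $\beta_1+\beta_2\le s$, because $A_1+A_2\le R$. Also $\beta_2=\frac{s^2}t\|R_{UU}\|_2^2\ge s^2-O(\delta)$. We may change the matrix by $O(\delta)$, since $\mu/t=O(\delta)$. After such a change, its off-diagonal entries are nonnegative and its column sums are nonpositive. Thus
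\[
\mu'=\mathsf P\mu+(\Xi'-\Xi)+O_*(1/t),
\]
where $\mathsf P$ is an $\ell^1$ contraction, $\mathsf P-I=O(1/t)$, and $\Xi$ is a martingale with increments $O(\delta)$. By Azuma's inequality, $\Xi=O_*(1)$ throughout, w.h.p. So the $\ell^1$ norm of $\mu-\Xi$ increases by at most $O_*(1/t)$ in each step, and $\mu=O_*(1)$. If $K$ is large enough, \eqref{eq:stop} never fails. This gives the second assertion.

Finally, by \eqref{eq:Dexp}, the increment of $\Psi$ is
\[
\log\mathcal D+\log\det(I-\tfrac pcR^+)+p=p(\sigma-c^{-1}\tr R)-2\Re(\bar z\gamma)+O_*(1/t).
\]
The main term is a martingale difference of size $O(\delta)$. Azuma's inequality gives the first assertion.
\end{proof}

\subsection{Approximate additivity}
\begin{prop}\label{prop:add}
For each $z$, the following hold w.h.p.
\begin{enumerate}[(i)]
\item If $J$ is an interval of $m-2$ blocks, then $\Psi([n])=\Psi(J)+O_*(1)$.
\item Let $J$ be an interval of $\ell\ge8$ blocks whose sweep starts at the block $a$. Let $J^-$ and $J^+$ be the intervals that remain when the blocks $a$ and $a+1$ are removed. Then
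\[
\Psi(J)=\Psi(J^-)+\Psi(J^+)+O_*(1+\ell/b).
\]
\end{enumerate}
\end{prop}

\begin{proof}
In (i), put $J^\circ=J$ and call the two missing blocks $a$ and $a+1$. In (ii), put $J^\circ=J^-\cup J^+$. The rows of $J^-$ and $J^+$ have disjoint supports, so $\bK_{J^\circ}$ is a direct sum and $\Psi(J^\circ)=\Psi(J^-)+\Psi(J^+)$. In both cases $R_{J^\circ}$ is regular, by Proposition \ref{prop:sweep}.

Add the block $a+1$. By Section \ref{sec:block}, $\Psi$ changes by $O_*(1)$, and regularity persists with larger parameters $O_*(1)$. Then apply Lemma \ref{lem:gap} to the block $a$, whose support we call $S$. We obtain sets $U$ and $J'$ with
\[
\Psi(J')=\Psi(J^\circ)+O_*(1),\qquad\sum_{j\in S}(H_{J'}R_{J'})_{jj}\le2K .
\]
By \eqref{eq:laplace}, adding the $K$ rows of $U$ increases $\Psi$ by at most $O_*(1)$. It remains to prove the lower bounds.

(i) Let the columns of the $c\times b$ matrix $V$ be an orthonormal basis of the projection of $\ker Y_{[n]\setminus a}$ to $\C^S$. Let $V_0$ be a $b\times b$ submatrix of $V$ whose determinant has the largest modulus. By Cramer's rule the entries of $VV_0^{-1}$ are bounded by one, so $\|V_0^{-1}\|\le c$. Write $Z-zE$ for the rows of $a$. The matrix $\sqrt c\,(Z-zE)VV_0^{-1}$ is the sum of a $b\times b$ iid matrix and an independent matrix of norm at most $n^3$. On $\Omega$ the iid matrix has the original, untruncated entries. Result \ref{res:jain} with $\alpha=e^{-\log^2n}$ shows that, w.h.p.,
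\[
s_{\min}((Z-zE)V)\ge e^{-\log^5n}.
\]
Let $N$ be a basis of $\ker Y_{J'}$ with $N^*H_{J'}N=I_K$. Then $|\det Y|^2=|\det\bK_{J'}|\,|\det Y_UN|^2$. Since $H_{J'}\le P_S$, every $v$ satisfies
\[
\|Y_UNv\|=\|Y_aNv\|\ge e^{-\log^5n}\|P_SNv\|\ge e^{-\log^5n}\|v\| .
\]
Hence $\Psi([n])\ge\Psi(J')-2K\log^5n$.

(ii) Consider the sweep $J_1=a,\dots,J_\ell=J$. For $U\subset a$ and $B_0\subset S$, let $\tilde\bK_k$ be obtained from $\bK_{J_k}$ by deleting the indices that belong to the rows $U$ and the columns $B_0$ of $Y$. By Markov's inequality, the sets $B$ with $|B\cap S|\le4K$ carry at least half of the sum \eqref{eq:CB} for $J'$. The weights $H_J$ vanish on $S$ and agree with $H_{J'}$ elsewhere. So for some $B_0$ with $|B_0|\le4K$,
\[
|\det\tilde\bK_\ell|\ge n^{-5K}|\det\bK_{J'}| .
\]
It therefore suffices to show that w.h.p., for all $U,B_0$ with $|U|=K$ and $|B_0|\le4K$,
\begin{equation}\label{eq:minor}
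q_\ell\le O_*(1+\ell/b),\qquad\text{where }q_k=\log|\det\tilde\bK_k/\det\bK_{J_k}| .
\end{equation}

Fix deterministic $U$ and $B_0$, and stop the sweep if the conclusion of Proposition \ref{prop:sweep} fails. If some $\tilde\bK_k$ is singular, then so is $\tilde\bK_\ell$, as in \eqref{eq:laplace}, and there is nothing to prove. The matrix $\bK_{J_1}^{-1}$ is the direct sum of an identity and a submatrix of $\bH_1^{-1}$ for $R=I$. So Jacobi's identity for minors gives $q_1\le O_*(1)$.

Define $\tilde R_k$ from $\tilde\bK_k$, padding with zeros. Let $\Upsilon_k$ be the restriction of $\tilde R_k-R_k$ to the columns of positive weight. It is Hermitian, has rank at most $5K$ and bounded norm, and vanishes on fresh columns. Replacing $R$ by $\tilde R$ in $\bH_1$ gives
\[
q_{k+1}-q_k=\log|\det(I-\Theta_k\Upsilon_k)|=-\tr\Theta_k\Upsilon_k+O_*(1/b).
\]
The second equality holds because the compression of $\Theta_k$ to the range of $\Upsilon_k$ is $O_*(b^{-1/2})$, by Proposition \ref{prop:block}(a) and \eqref{eq:conc}. For the same reason $\tilde\Theta_k=(I-\Theta_k\Upsilon_k)^{-1}\Theta_k$ is $O_*(1)$. By \eqref{eq:update}, $\Upsilon_{k+1}$ is a restriction of
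\[
(I+R_k\Theta_k)\,\Upsilon_k\,(I+\tilde\Theta_k\tilde R_k).
\]
For a test vector $v$ it follows that $\|v^*\Upsilon_{k+1}\|=O_*(\|v^*\Upsilon_k\|+b^{-1/2})$. For $k\ge6$ every active block was fresh four steps earlier, and so $\Pi\Upsilon_k=O_*(b^{-1/2})$.

Proposition \ref{prop:block}(b) now shows that $\tr\Theta_k\Upsilon_k$ has conditional mean $O_*(1/b)$ for $k\ge6$. Its centered part is subgaussian with parameter $O_*(b^{-1/2})$. Thus \eqref{eq:mart} gives \eqref{eq:minor} for the fixed pair.

Apart from Proposition \ref{prop:sweep}, which does not involve $U$ or $B_0$, we used only the exponential tail bounds \eqref{eq:conc} and \eqref{eq:mart}. Enlarging the deviations by a factor $K\CL=O_*(1)$ makes their failure probability at most $e^{-K\CL}$. A union bound over the at most $n^{6K}$ pairs completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

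Let $\varphi(z)=f((z-z_0)/r)$ and $\chi(z)=\big((1+\tau/2)^2-|z-z_0|^2/r^2\big)_+^4$. Both choices $\phi\in\{\varphi,\chi\}$ satisfy
\[
|\phi|\le C\chi,\qquad|\nabla\phi|\le Cr^{-1}\sqrt\chi,\qquad|\Delta\phi|\le Cr^{-2}.
\]
Since $\Delta\log|z|^2=4\pi\delta_0$,
\begin{equation}\label{eq:girko}
\sum_i\varphi(\lambda_i(X))-\frac n\pi\int\varphi=\frac1{4\pi}\int\Delta\varphi\,\Psi([n]).
\end{equation}

Estimates for fixed $z$ can be integrated as follows. Suppose a random function $u$ always satisfies $\|u\|_{L^2}\le n^3$, and that $|u(z)|\le B$ w.h.p., uniformly in $z$. By Fubini's theorem and Markov's inequality, the set $\{|u|>B\}$ has area at most $n^{-10}$ w.h.p. Hence $|\int\Delta\phi\,u|\le CB+1$ w.h.p. For a union of blocks $J$ we have $\|\Psi(J)\|_{L^2}\le Cn\log n$. Indeed, \eqref{eq:laplace} bounds $\Psi(J)$ from above, and the term $B=J^c$ of \eqref{eq:CB} bounds it from below through a monic polynomial with roots of size $O(n)$.

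\subsection{Short intervals}
\begin{lem}\label{lem:short}
There is an absolute constant $C_1$ with the following property. If $J$ is an interval of $\ell\le b/\CL^{C_1}$ blocks, then w.h.p.
\[
\int\Delta\varphi\,\Psi(J)=O_*(1+\ell^2r^2).
\]
\end{lem}

\begin{proof}
Sweep $J$. Let $\kappa_k$ be the function of Lemma \ref{lem:curv} for $J_k$, with $\kappa_0=b$, and put $\mathcal A_k=\int\chi\kappa_k$. By that lemma, $F_k$ and $Q_k=Q((R_k)_{SS},z)$ are smooth functions of $z$, whether or not $R_k$ is regular. In step $k$ we have, for every $z$,
\[
\|\nabla\bH_t\|_2^2+\|\Delta\bH_t\|_1\le C\kappa_k .
\]
Duhamel's formula gives $\|\nabla\bG_t\|_2^2+\|\Delta\bG_t\|_1=O_*(\kappa_k)$. Hence $\Delta Q_k=O_*(\kappa_k/b)$, and integration by parts gives
\[
\int\Delta\phi\,(g+Q_k)=O_*(\mathcal A_k/b).
\]

Let $\E_k$ be the expectation over the block added in step $k$. We have $\nabla F_k=\tr(\bG_1\nabla\bH_1)+b\nabla p$, and $\nabla\bH_1$ does not depend on that block. By \eqref{eq:conc},
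\[
\int\Delta\phi\,(F_k-\E_kF_k)=-\int\nabla\phi\cdot\nabla(F_k-\E_kF_k)
\]
is conditionally centered and subgaussian, with parameter $O_*(\int|\nabla\phi|\sqrt{\kappa_k/b})=O_*(\sqrt{\mathcal A_k/b})$.

For each $z$, Propositions \ref{prop:sweep} and \ref{prop:block}(c) give, w.h.p.,
\begin{equation}\label{eq:decomp}
\Psi(J_k)=\sum_{j<k}\big(g+Q_j+F_j-\E_jF_j\big)+O_*(k/b).
\end{equation}
We integrate this and use \eqref{eq:mart}. There is an absolute constant $C_2$ such that w.h.p., for all $k\le\ell$ and both choices of $\phi$,
\begin{equation}\label{eq:boot}
\Big|\int\Delta\phi\,\Psi(J_k)\Big|\le\CL^{C_2}\Big(1+\frac\ell b\max_{j\le\ell}\mathcal A_j\Big).
\end{equation}
On the other hand, Lemma \ref{lem:curv} gives $\mathcal A_k\le\int\Delta\chi\,\Psi(J_k)+C\ell br^2$. With $C_1=C_2+1$, the case $\phi=\chi$ of \eqref{eq:boot} yields $\max_j\mathcal A_j\le C\ell br^2+2\CL^{C_2}$. Insert this in \eqref{eq:boot} with $\phi=\varphi$.
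\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\ell_0=\min\{8/r,\,b/\CL^{C_1}\}\ge8$. Start with an interval of $m-2$ blocks. As long as an interval has more than $\ell_0$ blocks, split it as in Proposition \ref{prop:add}(ii). This takes $O(\log n)$ generations, and the intervals in each generation have total length at most $m$. The process ends with a family $\mathcal J$ of $O(1+m/\ell_0)$ intervals, each of at most $\ell_0$ blocks. By Proposition \ref{prop:add}, for each $z$, w.h.p.
\[
\Psi([n])=\sum_{J\in\mathcal J}\Psi(J)+O_*(1+m/\ell_0+m/b).
\]
Integrate against $\Delta\varphi$. By Lemma \ref{lem:short}, each $J\in\mathcal J$ contributes $O_*(1)$. So w.h.p.\ the quantity \eqref{eq:girko} is
\[
O_*(1+mr+m/b)=O_*\Big(1+\frac{nr}b+\frac n{b^2}\Big).
\]
The exponent of $\CL$ is absolute, so both assertions follow from the choice of $\CL$. \qed

\begin{rem}\label{rem:sharp}
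Let $\xi$ be uniform on $\{\pm1,\pm i\}$. Then $Q=0$. By \eqref{eq:g}, \eqref{eq:decomp} and Proposition \ref{prop:add}(i), w.h.p.\ the quantity \eqref{eq:girko} equals
\[
\frac m{24\pi}\int\Delta\varphi\,(1-|z|^2)^2+O_*\big(\sqrt m+m/\sqrt b\big).
\]
So for fixed $z_0$ and $r$, a generic $f$, and $n^\epsilon\le b\le n^{1-\epsilon}$, the left side of \eqref{eq:main} has the exact order $n/b$.
\end{rem}

\appendix
\section{Auxiliary tools}

Let $d_k$ be martingale differences which are conditionally subgaussian with predictable parameters $\sigma_k$. The exponential supermartingale gives, for fixed $k'\le k''$ and $u>0$,
\begin{equation}\label{eq:mart}
\Pb\Big(\Big|\sum_{k'\le k<k''}d_k\Big|>u+C\sum_{k'\le k<k''}\sigma_k^2\Big)\le4e^{-u/2}.
\end{equation}

\begin{result}[Cumulant expansion; see \cite{KKP,HK}]\label{res:cum}
Let $\zeta$ be a centered complex random variable with $|\zeta|\le\eta$. Let $\kappa_{k,l}$ be the joint cumulant of $k$ copies of $\zeta$ and $l$ copies of $\bar\zeta$. For smooth $G$,
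\[
\E\zeta G(\zeta)=\sum_{1\le k+l<N}\frac{\kappa_{k+1,l}}{k!\,l!}\E\,\partial^k\bar\partial^lG(\zeta)+O_N\Big(\eta^{N+1}\sup_{|w|\le\eta}|\nabla^NG(w)|\Big).
\]
\end{result}

\begin{result}[Theorem 1.1 from \cite{Ja}]\label{res:jain}
Let $N$ be a $b\times b$ matrix of iid copies of a complex random variable $\xi$ with mean zero and variance one. Let $M$ be deterministic with $\|M\|\le2^{b^{0.001}}$. For $\alpha\ge2^{-b^{0.001}}$,
\[
\Pb\Big(s_{\min}(M+N)\le\big(C_\xi(\|M\|+\sqrt b)\alpha^{-1}b^2\big)^{-300\log(1/\alpha)/\log b}\Big)\le C_\xi\alpha .
\]
\end{result}

In the next two lemmas, $Z$ and $\bX$ are as in Section \ref{sec:block}.

\begin{lem}\label{lem:conc}
Let $\bH=\mathbb B+\sqrt t\,\bX$, where $\mathbb B$ is deterministic and Hermitian. Suppose $\int|\hat G(u)|(1+|u|)^2du=O_*(1)$. For deterministic $A$, the variable $\tr AG(\bH)-\E\tr AG(\bH)$ is subgaussian with parameter $O_*(\|A\|_2/\sqrt b)$.
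\end{lem}

\begin{proof}
By \cite[Theorem 6.7]{BLM}, a real function of independent variables is subgaussian about its mean with parameter $\sqrt v$, provided that at every point the squares of its largest changes in the single coordinates sum to at most $v$.

Changing $Z_{ij}$ adds to $\bH$ an off-diagonal matrix on the indices $\{i,j\}$, of norm at most $\eta=2\CL/\sqrt c$. Apply Duhamel's formula twice, keeping the perturbed exponential in the middle. This bounds the change of $\tr Ae^{\mathrm iu\bH}$ by averages of
\[
|u|\eta\,(|A'_{ij}|+|A'_{ji}|)\qquad\text{and}\qquad u^2\eta^2\sum_{k,l\in\{i,j\}}|A'_{kl}| .
\]
The averages are over matrices $A'=e^{\mathrm iu_1\bH}Ae^{\mathrm iu_2\bH}$, which do not depend on $(i,j)$ and satisfy $\|A'\|_2=\|A\|_2$. The $\ell^2$ norm of these bounds over $(i,j)$ is at most $C(|u|\eta+u^2\eta^2\sqrt b)\|A\|_2$. Integrate against $|\hat G|$.
\end{proof}

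\begin{lem}\label{lem:rect}
Let $V$ be a deterministic $c\times l$ matrix with orthonormal columns, where $|l-b|\ge b/10$. Let $B$ be deterministic with $\|B\|\le2$. With probability $1-O(e^{-\sqrt b})$, we have $\|Z\|\le C\CL$, and all $\min(b,l)$ singular values of $\Gamma=ZV+B$ are at least $\CL^{-C}$.
\end{lem}

\begin{proof}
The bound on $\|Z\|$ is the standard net estimate for subgaussian matrices. For a vector $\mathbf x$ of iid copies of $\xi$ and deterministic $A$ and $w$, Talagrand's convex concentration inequality gives
\begin{equation}\label{eq:small}
\Pb\big(\|A\mathbf x+w\|\le\tfrac12\|A\|_2\big)\le C\exp\big(-c_0\|A\|_2^2/(\CL^2\|A\|^2)\big).
\end{equation}
Let $d=\lfloor b/\CL^3\rfloor$. Consider any $k'\times l'$ matrix of the same form as $\Gamma$, with $k'\le b$, and keep its first $\min(k',l')-d$ rows. By \eqref{eq:small}, each of them has squared distance at least $d/(4c)$ from the span of the others. By the negative second moment identity \cite{TV}, the singular values of this submatrix satisfy $\sum s_i^{-2}\le4bc/d$. So at most $2d$ of the $\min(k',l')$ singular values of the $k'\times l'$ matrix are below $d/(4b)$.

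Suppose $l\le0.9b$. Apply this observation to the first $\lceil0.9b\rceil$ rows of $\Gamma$. They determine a subspace $\mathcal E$ of dimension at most $2d$ such that $\|\Gamma v\|\ge\frac d{4b}\dist(v,\mathcal E)$ for all $v$. For a fixed unit vector $v\in\mathcal E$, we apply \eqref{eq:small} to the remaining rows. It gives $\|\Gamma v\|\ge c_0$ with probability $1-Ce^{-c_0b/\CL^2}$. A net of size $(C\CL)^{4d}$ extends this to all unit vectors of $\mathcal E$. Together with $\|\Gamma\|\le C\CL$, the two bounds prove the claim.

Suppose $l\ge1.1b$. Let $S'$ index the $\lfloor b/10\rfloor$ rows of $V$ of largest norm, so that $\|P_{S'}V\|_2^2\ge b/40$. The restriction of $\Gamma$ to $\ker P_{S'}V$, a space of dimension at least $b$, does not depend on the columns $S'$ of $Z$. It determines a subspace $\mathcal E\subset\C^b$ of dimension at most $2d$ with $\|\Gamma^*v\|\ge\frac d{4b}\dist(v,\mathcal E)$. We conclude as before, applying \eqref{eq:small} to the columns $S'$ of $Z$.
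\end{proof}

\end{document}
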